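# The second-order exponent of the star discrepancy in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independent uniform points in $[0,1)^d$ have star discrepancy of order $\sqrt{d/n}$. The classical bounds for low-discrepancy sets improve on this only when the number $n$ of points is at least exponential in $d$. We determine how much the best point sets gain over the Monte Carlo rate below that scale. Whenever $(\log d)^2\ll\log n\ll d$, the minimal star discrepancy equals
$$n^{-\frac12-\frac{1+o(1)}{2\log_2(d/\log n)}}.$$
The same formula holds for the discrepancy over all axis-parallel boxes, and for cubature rules with nonnegative weights. The lower bound tests a point set against boxes obtained by deleting thin random slabs. The upper bound corrects an independent sample with a much smaller second sample. As consequences, we obtain the inverse of the star discrepancy to second order in this range, and we show that the best constant in a bound of order $n^{-1/2-\delta}$ is $\exp\big(d\,2^{-(1+o(1))/(2\delta)}\big)$ for small $\delta$ and large $d$.

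## 1. Introduction

### 1.1 Background and motivation

The star discrepancy of points $x_1,\dots,x_n\in[0,1)^d$ is the largest error made when the volume of an anchored box $\prod_i[0,t_i)$ is estimated by the fraction of the points that it contains. Through the Koksma–Hlawka inequality, it controls the worst-case error of quasi-Monte Carlo integration (Niederreiter, 1992). Let $D^*(n,d)$ be its infimum over all choices of $n$ points, and let
$$n^*(\varepsilon,d)=\min\{n:D^*(n,d)\le\varepsilon\}$$
be its inverse.

For fixed $d$, low-discrepancy constructions achieve the order $(\log n)^{d-1}/n$. Even with the best constants (Niederreiter and Xing, 1996), these bounds become informative only for $n$ at least exponential in $d$. For smaller $n$, the benchmark is the theorem of Heinrich, Novak, Wasilkowski and Woźniakowski (2001),
$$D^*(n,d)\le C\sqrt{d/n},\qquad n^*(\varepsilon,d)\le C\,d\,\varepsilon^{-2}.\tag{1}$$
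Aistleitner (2011) made the constant explicit, Gnewuch (2008) treated unanchored boxes, and Doerr (2014) showed that independent points do no better. For arbitrary points, Hinrichs (2004) proved $n^*(\varepsilon,d)\ge c\,d/\varepsilon$ for small $\varepsilon$.

The true dependence on $\varepsilon$, and the possibility of improving it at the expense of the dependence on $d$, are long-standing problems (Heinrich, 2003; Novak and Woźniakowski, 2010). The closest earlier work that we know is a recent preprint of Dick (2026), which we cite from memory and do not use. It shows that the exponent $2$ in (1) cannot be lowered in a bound that is polynomial in $d$ and $1/\varepsilon$. This leaves two quantitative questions. How large is the gain over $n^{-1/2}$ between the polynomial and exponential scales? What dependence on $d$ is needed to improve the exponent?

We answer both. If $\log n/(\log d)^2\to\infty$ and $(\log n)/d\to0$, then
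$$D^*(n,d)=n^{-\frac12-\frac{1+o(1)}{2\log_2(d/\log n)}}.\tag{2}$$
This follows from the non-asymptotic bounds of Section 3, which also reach into the exponential scale and answer the second question in Section 4.

Our upper and lower bounds differ by a factor $\sqrt d$ and by smaller error terms. They therefore do not determine the order of $D^*(n,d)$ when $\log n=O((\log d)^2)$. All proofs are collected in the Supplementary Material.

### 1.2 One parameter for anchored and unanchored boxes

Write $D^{\mathrm{ext}}(n,d)$ for the analogue of $D^*(n,d)$ in which all boxes $\prod_i[a_i,b_i)\subseteq[0,1)^d$ are tested, so that $D^*\le D^{\mathrm{ext}}$. Both quantities are governed by
$$L=\log\frac d{\log n},\qquad \kappa=\frac{\log n}{L}.\tag{3}$$
In this notation, (2) reads $D^*(n,d)=n^{-1/2}\,2^{-(1/2+o(1))\kappa}$.

The following heuristic explains the formula. Since $\log\binom d\kappa\approx\log n$, a set of $n$ points can balance interactions among about $\kappa$ coordinates. Consider a box obtained by deleting many thin slabs of total width $t$. The part of its variance carried by interactions of order $\kappa$ is about $e^{-2t}t^\kappa/\kappa!$. This is largest at $t=\kappa/2$, where it is roughly $2^{-\kappa}$.

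Throughout, $\log$ is the natural logarithm. The letters $c,C$ denote positive absolute constants that may change from line to line.

### 1.3 Thin slabs and two-stage sampling

The lower bound belongs to the orthogonal-function method of Roth (1954). We apply Bessel's inequality in the biased Walsh basis (O'Donnell, 2014, Chapter 8) to a random choice of slabs. The slabs are so thin that an intersection of slightly more than $\kappa$ of them has volume far below $1/n$. A point lying in such an intersection then produces a coefficient that neither the volume term nor the other points can cancel.

The upper bound combines a sparse tensor-product space, in the manner of Smolyak (1963), with the separation of a main part in Monte Carlo integration (Bakhvalov, 1959). That separation normally produces unequal weights. We realize it with equal weights by drawing a second sample from a perturbed density. The diagonal of the projection kernel controls the required sample size, as it does in least-squares approximation (Cohen, Davenport and Leviatan, 2013). Bansal and Jiang (2025) obtain a different improvement of Monte Carlo integration, based on vector balancing.

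### 1.4 Application to tractability

Section 4 turns these bounds into a second-order formula for $n^*(\varepsilon,d)$ and a trade-off between the exponent of $n$ and the dependence on $d$. No bound of the form $e^{o(d)}n^{-1/2-\delta}$ holds with $\delta>0$. On the other hand, every exponential factor $(1+\eta)^d$, however small $\eta>0$ is, allows some $\delta>0$.

## 2. Low-Order Structure of Boxes

### 2.1 Approximation by low-order interactions

The first ingredient approximates all box indicators with squared error close to $2^{-k}$. Distances are taken in $L^2([0,1)^d)$.

**Proposition 1 (Approximation of boxes).** *Let $0<\theta\le1/2$, let $q\ge4$ and $k\ge0$ be integers, and put $s=\lceil\log_2(1/\theta)\rceil$. There is a linear space $V$ containing the constants such that*
$$\dim V\le(4sq/\theta)^k e^{\theta d},\qquad \operatorname{dist}(1_B,V)^2\le2^{-k}\exp\Big(\frac{4k+16\theta d}{q}\Big)$$
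*for every box $B$. The functions in $V$ are constant on the cubes of the grid with mesh $1/(q2^s4^k)$.*

The underlying one-dimensional mesh is graded towards the endpoints. This resolves slabs of width $\theta$ with only $O(q\log(1/\theta))$ cells, which is what yields the exact constant in (2).

### 2.2 Equal-weight rules from approximating spaces

The second ingredient turns an approximation error into a gain over independent sampling.

**Proposition 2 (Two-stage sampling).** *There is an absolute constant $A\ge2$ with the following property. Let $Q\ge2$ be an integer and let $0<\sigma\le1$. Let $V$ be an $N$-dimensional space, containing the constants, of functions that are constant on the cubes of the grid with mesh $1/Q$. Suppose that $\operatorname{dist}(1_B,V)\le\sigma$ for every box $B$, and that*
$$n\ge A\,N\sigma^{-6}\,d\log Q.\tag{4}$$
*Then*
$$D^{\mathrm{ext}}(n,d)\le C\sigma\sqrt{\frac{d\log Q}{n}}+\frac{2d}{Q}.$$

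Condition (4) is linear in $N$, so it allows spaces of dimension $n^{1-o(1)}$ in our application. A quadratic dependence would halve the second-order term in the upper bound.

## 3. Matching Bounds for the Minimal Discrepancy

### 3.1 Problem formulation

We state the lower bound for weighted point sets. For a finite nonnegative measure $\mu$ on $[0,1)^d$, define
$$D^*(\mu)=\sup_{t\in[0,1]^d}\Big|\mu\Big(\prod_i[0,t_i)\Big)-\prod_it_i\Big|.$$
The total mass of $\mu$ need not be one. Ordinary point sets correspond to $\mu=n^{-1}\sum_i\delta_{x_i}$.

### 3.2 Lower and upper bounds

Below, $L_0$ is a sufficiently large absolute constant.

**Theorem 3 (Lower bound).** *Let $n\ge d\ge3$, define $L$ and $\kappa$ by (3), and assume $L\ge L_0$. Every nonnegative measure $\mu$ supported on at most $n$ points satisfies*
$$D^*(\mu)\ge c\,n^{-1/2}\,2^{-\kappa/2}\,\kappa^{-1/4}e^{-C\kappa/L}.$$

In the upper bound we let $L$ be a free parameter, so that arbitrarily large $n$ is covered.

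**Theorem 4 (Upper bound).** *Let $L\ge L_0$, let $n\ge\max\{d,16\}$ satisfy $\log n\ge de^{-L}$, and put $\kappa=(\log n)/L$. Then*
$$D^{\mathrm{ext}}(n,d)\le\sqrt{d/n}\;2^{-\kappa/2}\,(\log n)^C\,e^{C\kappa(\log L)/L}.$$

The choice (3) is admissible in Theorem 4. For this choice, $\log\log n$ and $\log\kappa$ are at most $\log d$. The two theorems therefore give the main result.

**Theorem 5 (Second-order exponent).** *Under the assumptions of Theorem 3, both $D=D^*(n,d)$ and $D=D^{\mathrm{ext}}(n,d)$ satisfy*
$$\Big|\log\big(\sqrt n\,D\big)+\frac{\log2}{2}\,\kappa\Big|\le C\Big(\kappa\frac{\log L}{L}+\log d\Big).$$
*The same holds when nonnegative weights are allowed.*

In the range of (2) we have $L\to\infty$ and $\log d=o(\kappa)$, since $\kappa\ge\log n/\log d$. Thus (2) follows.

#### 3.2.1 Comparison with earlier bounds

For $n=\lceil\exp(d^\gamma)\rceil$ with $0<\gamma<1$, the exponent of $1/n$ in (2) is
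$$\frac12+\frac{1+o(1)}{2(1-\gamma)\log_2d}.$$
The bound (1) is therefore too large by a factor $\exp(\Theta(d^\gamma/\log d))$. The lower bound of Hinrichs (2004) has exponent $1-o(1)$ in this regime.

For $n=\lceil e^{\rho d}\rceil$, letting first $d\to\infty$ and then $\rho\to0$, Theorem 5 gives the exponent
$$\frac12+\frac{1+o(1)}{2\log_2(1/\rho)}.$$
The Monte Carlo rate is thus beaten by a power of $n$ at every small positive exponential rate $\rho$.

## 4. Consequences for the Inverse of the Star Discrepancy

Inverting the bounds of Section 3 gives the number of points needed for a prescribed accuracy.

**Theorem 6 (Inverse of the star discrepancy).** *Suppose that $\log(1/\varepsilon)/(\log d)^2\to\infty$ and $\log(1/\varepsilon)/d\to0$. Then*
$$\frac{\log n^*(\varepsilon,d)}{\log(1/\varepsilon)}=2-\frac{2+o(1)}{\log_2\big(d/\log(1/\varepsilon)\big)}.$$

To measure the price of a better exponent, let
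$$B_\delta(d)=\sup_{n\ge1}n^{1/2+\delta}D^*(n,d).$$
This is the smallest constant for which $D^*(n,d)\le B_\delta(d)\,n^{-1/2-\delta}$ holds for all $n$.

**Theorem 7 (Price of improving the Monte Carlo exponent).** *For every $\zeta\in(0,1)$ there is $\delta_0>0$ such that, for each $0<\delta<\delta_0$ and all sufficiently large $d$,*
$$d\,2^{-(1+\zeta)/(2\delta)}\le\log B_\delta(d)\le d\,2^{-(1-\zeta)/(2\delta)}.$$

Both theorems hold for unanchored boxes as well, with the same proofs.

## 5. Discussion

Between the quasi-polynomial and exponential scales, the best point sets gain a factor $\sqrt2$ over the Monte Carlo rate for each order of interaction that $n$ points can balance. Allowing nonnegative weights or testing unanchored boxes does not change this constant.

Several questions lie beyond our results. Theorem 3 rests on a mean-square estimate, so it does not capture the factor $\sqrt d$ in Theorem 4. At a fixed exponential rate $n=e^{\rho d}$, the gain in the exponent is determined only up to a relative error that vanishes as $\rho\to0$. The lower bound uses positivity and does not cover signed weights. Finally, the point sets in Theorem 4 are random, and we have no explicit construction of the same quality.

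# Supplementary Material

## A. Proofs

### A.1 Proof of Proposition 1

Cut $[0,1)$ at the points $2^{-i}$ and $1-2^{-i}$, $1\le i\le s$. Divide each of the resulting $2s$ intervals into $q$ equal cells. This gives a partition $\mathcal P_1$ with $M=2sq$ cells. A cell whose interior contains $u$ has length at most
$$q^{-1}\max\{\min(u,1-u),\theta\}.\tag{A.1}$$
For $\ell\ge2$, obtain $\mathcal P_\ell$ by dividing every cell of $\mathcal P_{\ell-1}$ into four equal parts.

Let $E_\ell$ be conditional expectation on $\mathcal P_\ell$, and let $E_0$ be the projection onto constants. Let $U_0$ be the space of constants, and for $\ell\ge1$ let $U_\ell$ be the range of $E_\ell-E_{\ell-1}$. Then $L^2[0,1)=\bigoplus_{\ell\ge0}U_\ell$, and $\dim U_\ell\le M4^{\ell-1}$ for $\ell\ge1$. Define
$$V=\bigoplus_{\ell_1+\dots+\ell_d\le k}U_{\ell_1}\otimes\dots\otimes U_{\ell_d}.$$
This space contains the constants and has the stated grid property. With $z=\theta/(2M)\le1/8$,
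$$\dim V\le z^{-k}\Big(1+\sum_{\ell\ge1}M4^{\ell-1}z^\ell\Big)^d\le z^{-k}(1+\theta)^d\le(4sq/\theta)^ke^{\theta d}.$$

Now let $I=[a,b)$ have length $\lambda$, and let $e_\ell(I)$ be the squared norm of the projection of $1_I$ onto $U_\ell$. Then $e_0(I)=\lambda^2$ and $e_1(I)\le\lambda(1-\lambda)$.

For $\ell\ge2$, the function $1_I-E_{\ell-1}1_I$ is bounded by one. It vanishes outside the cells of $\mathcal P_{\ell-1}$ whose interiors contain $a$ or $b$. Since $a+(1-b)=1-\lambda$, (A.1) gives
$$e_\ell(I)\le\|1_I-E_{\ell-1}1_I\|_2^2\le4^{-(\ell-2)}\,\frac{1-\lambda+2\theta}{q}.$$

Put $\omega=2/(1+4/q)\in[1,2]$. Using $\omega^\ell\le\omega2^{\ell-1}$ and summing the geometric series,
$$\sum_{\ell\ge0}\omega^\ell e_\ell(I)\le\lambda^2+(1-\lambda)\,\omega\Big(\lambda+\frac4q\Big)+\frac{16\theta}{q}\le1+\frac{16\theta}{q}.$$
The last step uses $\omega(\lambda+4/q)\le1+\lambda$. This inequality is linear in $\lambda$ and holds at $\lambda=0$ and $\lambda=1$.

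For $B=I_1\times\dots\times I_d$, it follows that
$$\operatorname{dist}(1_B,V)^2=\sum_{\ell_1+\dots+\ell_d>k}\ \prod_{i=1}^de_{\ell_i}(I_i)\le\omega^{-k}\Big(1+\frac{16\theta}{q}\Big)^d\le2^{-k}e^{(4k+16\theta d)/q}.\qquad\square$$

### A.2 Proof of Proposition 2

We use two standard inequalities (Boucheron, Lugosi and Massart, 2013, Chapter 2). Let $W$ be a sum of at most $r$ independent centered variables, each with variance at most $v$ and absolute value at most $b$. For every $u>0$,
$$\mathbb P\big(|W|>\sqrt{2rvu}+bu\big)\le2e^{-u},\qquad\mathbb P\big(|W|>b\sqrt{2ru}\big)\le2e^{-u}.\tag{A.2}$$

Put $\Lambda=d\log Q$. Let $\mathcal F$ consist of the functions $f=1_B-\operatorname{vol}(B)$, where $B$ is a box with vertices on the grid. Then $|\mathcal F|\le(Q+1)^{2d}\le e^{4\Lambda}$.

Every box lies between two grid boxes, the smaller possibly empty, whose volumes differ from its own by at most $2d/Q$. It therefore suffices to find $n$ points such that
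$$\Big|\sum_{i=1}^nf(x_i)\Big|\le C\sigma\sqrt{n\Lambda}\qquad\text{for all }f\in\mathcal F.\tag{A.3}$$

*Truncating the kernel.* Let $\Pi$ be the orthogonal projection onto $V$, with kernel $K$. Put
$$R=N/\sigma^2,\qquad G=\{x:K(x,x)\le R\}.$$
Since $\int K(x,x)\,dx=N$, Markov's inequality gives $\operatorname{vol}(G^c)\le\sigma^2$. The kernel $K_G(x,y)=1_G(x)K(x,y)1_G(y)$ satisfies
$$|K_G(x,y)|\le R,\qquad\int K_G(x,y)^2\,dx\le R.$$

For $f\in\mathcal F$, define $g_f=f-1_G\Pi(1_Gf)$. Then
$$g_f=1_{G^c}f+1_G(f-\Pi f)+1_G\Pi(1_{G^c}f).$$
Each term has $L^2$ norm at most $\sigma$, because $|f|\le1$ and $V$ contains the constants. Together with the Cauchy–Schwarz inequality, this gives
$$\|g_f\|_2\le3\sigma,\qquad\|g_f\|_\infty\le1+\sqrt R.$$

*The first sample.* Let $m=\lceil\sigma^2n\rceil\le n$. By (4), $\sigma^2n\ge1$, so $m\le2\sigma^2n$. Draw independent uniform points $X_1,\dots,X_{n-m}$ and set
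$$h(y)=\sum_{i=1}^{n-m}\Big(K_G(X_i,y)-\int K_G(x,y)\,dx\Big).$$
The function $h$ is constant on each of the $Q^d$ grid cubes. Apply the first inequality in (A.2) with $u=8\Lambda$, and take a union bound over these cubes and over $\mathcal F$. With positive probability,
$$\|h\|_\infty\le C\big(\sqrt{nR\Lambda}+R\Lambda\big)$$
and
$$\max_{f\in\mathcal F}\Big|\sum_i\Big(g_f(X_i)-\int g_f\Big)\Big|\le C\big(\sigma\sqrt{n\Lambda}+\sqrt R\,\Lambda\big).$$

Fix such a sample. Condition (4) says that $R\Lambda\le\sigma^4n/A$. For $A$ large enough, it follows that
$$\|h\|_\infty\le m/2,\qquad\max_{f\in\mathcal F}\Big|\sum_i\Big(g_f(X_i)-\int g_f\Big)\Big|\le C\sigma\sqrt{n\Lambda}.\tag{A.4}$$

*The second sample.* By (A.4),
$$\rho=1-\frac1m\Big(h-\int h\Big)$$
is a probability density. Draw $Y_1,\dots,Y_m$ independently from $\rho$. Since $\int f=0$,
$$m\int f\rho=-\int fh=-\sum_i\Big([1_G\Pi(1_Gf)](X_i)-\int1_G\Pi(1_Gf)\Big).$$
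Consequently,
$$\sum_if(X_i)+\sum_jf(Y_j)=\sum_i\Big(g_f(X_i)-\int g_f\Big)+\sum_j\Big(f(Y_j)-\int f\rho\Big).$$

The first sum on the right is controlled by (A.4). By the second inequality in (A.2) and a union bound, with positive probability the second sum is at most $C\sqrt{m\Lambda}\le C\sigma\sqrt{n\Lambda}$ in absolute value for all $f\in\mathcal F$. This proves (A.3). $\square$

### A.3 Proof of Theorem 3

Write $\mu=\sum_xa_x\delta_x$ and $D=D^*(\mu)$. Since $n\ge d$, we have $\kappa\ge1$. Set
$$j=\lceil\kappa(1+12/L)\rceil,\qquad p=\frac1L,\qquad T=\frac{j}{2p},\qquad w=\frac Td.$$
For $L\ge12$,
$$\kappa\le j\le3\kappa,\qquad\frac L2\le T\le\frac32\log n,\qquad w\le\frac32e^{-L}.$$
In particular, $T$ and $n$ are large when $L_0$ is large. If $D>1/T$, then $D>2/(3\log n)\ge n^{-1/2}$ and the claim follows. We therefore assume $D\le1/T$.

For $x\in[0,1)^d$, let
$$S(x)=\{i:x_i\ge1-w\}$$
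be the set of slabs containing $x$. For $\xi\in\{0,1\}^d$, the signed discrepancy of the box $\prod_i[0,1-w\xi_i)$ is
$$\Delta(\xi)=\sum_xa_x\prod_{i\in S(x)}(1-\xi_i)-\prod_{i=1}^d(1-w\xi_i),\qquad|\Delta(\xi)|\le D.\tag{A.5}$$

*Most of the mass lies in about $T$ slabs.* Average (A.5) over independent $\xi_i$ with $\mathbb P(\xi_i=0)=z$. This gives
$$\Big|\int z^{|S(x)|}\,d\mu(x)-\int z^{|S(x)|}\,dx\Big|\le D\qquad(0<z\le1).\tag{A.6}$$

Let $Z(x)=(1-1/T)^{|S(x)|}$ and $z_0=(1-1/T)^T\ge1/4$. Under Lebesgue measure, $|S(x)|$ is binomial with mean $T$ and variance at most $T$. The map $r\mapsto(1-1/T)^r$ is $(2/T)$-Lipschitz on $[0,\infty)$, so $\int(Z-z_0)^2\,dx\le4/T$. Expanding the square and applying (A.6) to its three terms,
$$\int(Z-z_0)^2\,d\mu\le\frac4T+4D\le\frac8T.$$

Hence $|Z-z_0|\le8/\sqrt T$ outside a set of $\mu$-mass at most $1/8$. Where this inequality holds, we have $Z\ge1/8$, and therefore
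$$\frac{\big||S(x)|-T\big|}{T}\le|\log Z(x)-\log z_0|\le\frac{64}{\sqrt T}.$$

Put $r_\pm=T\pm64\sqrt T$. Call an atom $x$ *good* if $r_-\le|S(x)|\le r_+$ and $a_x\ge1/(4n)$. The total mass of $\mu$ is at least $1-D\ge7/8$. Thus the good atoms have mass at least $7/8-1/8-1/4=1/2$, and the Cauchy–Schwarz inequality gives
$$\sum_{x\text{ good}}a_x^2\ge\frac1{4n}.\tag{A.7}$$

*Coefficients of order $j$ cannot cancel.* Now let the $\xi_i$ be independent with $\mathbb P(\xi_i=1)=p$. The functions
$$\chi_J(\xi)=\prod_{i\in J}\frac{p-\xi_i}{\sqrt{p(1-p)}},\qquad J\subseteq\{1,\dots,d\},$$
are orthonormal. For $|J|=j$, (A.5) gives $\mathbb E[\Delta\chi_J]=(p(1-p))^{j/2}\,b(J)$, where
$$b(J)=\sum_{x:\,S(x)\supseteq J}a_x(1-p)^{|S(x)|-j}-w^j(1-pw)^{d-j}.$$

Let $\beta=(1-p)^{r_+}$. Since $r_+\le2T$, we have $\beta\ge e^{-4pT}=e^{-2j}$. Moreover,
$$j(L-3)\ge\kappa\Big(L+9-\frac{36}L\Big)\ge\log n+6.$$
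It follows that
$$\frac{w^j}{\beta}\le\Big(\frac32e^{2-L}\Big)^j\le e^{-j(L-3)}\le\frac1{8n}.$$

Every term in the sum defining $b(J)$ is nonnegative, and each good atom in that sum contributes at least $a_x\beta\ge\beta/(4n)$. So, if $J\subseteq S(x)$ for at least one good atom,
$$b(J)\ge\frac\beta2\sum_{\substack{x\text{ good}\\S(x)\supseteq J}}a_x.$$
Square this inequality, discard the nonnegative cross terms, and sum over these $J$. By (A.7),
$$\sum_{|J|=j}b(J)^2\ge\frac{\beta^2}4\sum_{x\text{ good}}a_x^2\binom{|S(x)|}j\ge\frac{\beta^2}{16n}\,\frac{(r_--j)^j}{j!}.$$
Here $r_->j$ because $j=2T/L$. Bessel's inequality now yields
$$D^2\ge\mathbb E\Delta^2\ge\frac{(1-p)^j\,\beta^2\,[p(r_--j)]^j}{16n\,j!}.\tag{A.8}$$

*Evaluating the bound.* Put $\tau=L^{-1}+T^{-1/2}$, which is small when $L_0$ is large. Since $pT=j/2$,
$$p(r_--j)=\frac j2\Big(1-\frac{64}{\sqrt T}-\frac2L\Big)\ge\frac j2\,e^{-C\tau}.$$
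Using $-\log(1-p)\le p+p^2$, we also have
$$(1-p)^j\beta^2\ge e^{-j-Cj\tau}.$$
Finally, $j!\le e\sqrt j\,(j/e)^j$. Substitution into (A.8) gives
$$D^2\ge\frac{c}{n\sqrt j}\,2^{-j}e^{-Cj\tau}.$$

Now $j/\sqrt T=\sqrt{2j/L}\le1+j/L$, so $j\tau\le1+6\kappa/L$. Also $j\le\kappa+12\kappa/L+1$. Therefore
$$D^2\ge c\,n^{-1}\kappa^{-1/2}\,2^{-\kappa}e^{-C\kappa/L},$$
which is the claim. $\square$

### A.4 Proof of Theorem 4

Put
$$\mathcal E=\kappa\frac{\log L}L+\log\log n\ge1.$$
It suffices to prove $D^{\mathrm{ext}}(n,d)\le\sqrt{d/n}\,2^{-\kappa/2}e^{C\mathcal E}$.

Take $\theta=e^{-L}/L$ and $q=\lceil L\rceil$ in Proposition 1. Then $s\le2L$, and the hypothesis on $n$ gives $\theta d\le\kappa$. For any integer $1\le k\le\kappa$, we obtain a space of dimension $N$ that approximates all box indicators to within $\sigma$, where
$$\log N\le kL+C\kappa\log L,\qquad\sigma^2=\min\{1,2^{-k}e^{20\kappa/L}\}.$$
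In particular, $\sigma^{-6}\le8^k$.

Use the refined grid $Q=q2^s4^k\,dn$. Since $\kappa\ge1$, we have $L\le\log n$, and hence $\log Q\le C\log n$. Also $\log d\le L+\log\log n$. Thus, for an absolute constant $C_1$ that does not depend on $k$,
$$\log\big(AN\sigma^{-6}d\log Q\big)\le kL+C\kappa\log L+L+2\log\log n+C\le L(k+C_1\mathcal E).$$

Choose $k=\lfloor\kappa-C_1\mathcal E\rfloor$. If $k\ge1$, the last expression is at most $\log n$, so (4) holds. Proposition 2 gives
$$D^{\mathrm{ext}}(n,d)\le C\sigma\sqrt{\frac{d\log n}n}+\frac2n.$$
The second term is absorbed by the first because $\sigma^2n\ge1$. Since $\sigma\le2^{-\kappa/2}e^{C\mathcal E}$, the desired bound follows.

If $k<1$, then $\kappa<1+C_1\mathcal E$. In this case take $n$ independent uniform points. The second inequality in (A.2), together with the grid approximation of Section A.2 for $Q=dn$, gives $D^{\mathrm{ext}}(n,d)\le C\sqrt{d\log n/n}$. This suffices because $2^{\kappa/2}\le e^{C\mathcal E}$. $\square$

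### A.5 Proof of Theorem 6

Put $u=\log(1/\varepsilon)$ and $\lambda=\log(d/u)$. The hypotheses give $\lambda\to\infty$ and $\log d=o(u/\lambda)$. For fixed $t>0$, let
$$n_t=\Big\lfloor\exp\Big(2u\Big(1-\frac{t\log2}\lambda\Big)\Big)\Big\rfloor.$$
For $n=n_t$, the parameters in (3) satisfy $L=\lambda+O(1)$ and $\kappa=(2+o(1))u/\lambda$. The lower bound of Theorem 3 and the upper bound of Theorem 4 are then both of the form
$$\varepsilon\,\exp\Big((t-1+o(1))\frac{u\log2}\lambda\Big).$$

If $t<1$, the upper bound is eventually below $\varepsilon$, so $n^*(\varepsilon,d)\le n_t$. If $t>1$, the lower bound eventually exceeds $\varepsilon$. It applies to all sets of at most $n_t$ points, so $n^*(\varepsilon,d)>n_t$. Letting $t\to1$ from both sides proves the result. $\square$

### A.6 Proof of Theorem 7

For the upper bound, take $L=(1-\zeta)(\log2)/(2\delta)$. If $\log n\le de^{-L}$, then $D^*(n,d)\le1$ gives
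$$n^{1/2+\delta}D^*(n,d)\le\exp(de^{-L}).$$

If $\log n>de^{-L}$ and $d$ is large, Theorem 4 applies and gives
$$n^{1/2+\delta}D^*(n,d)\le\sqrt d\,(\log n)^Cn^{-a},\qquad a=\frac{\zeta\delta}{1-\zeta}-C\frac{\log L}{L^2}.$$
We have $a>0$ for small $\delta$. Since $d<e^L\log n$, the right-hand side is at most one for large $d$, uniformly over these $n$. Hence
$$\log B_\delta(d)\le de^{-L}=d\,2^{-(1-\zeta)/(2\delta)}.$$

For the lower bound, take $L'=(1+\zeta/2)(\log2)/(2\delta)$ and $n=\lceil\exp(de^{-L'})\rceil$. As $d\to\infty$, the parameter $L$ in (3) tends to $L'$. Theorem 3 yields
$$\frac{\log\big(n^{1/2+\delta}D^*(n,d)\big)}{\log n}\ge\delta-\frac{\log2}{2L'}-\frac C{L'^2}-o(1)=\frac{\zeta\delta}{2+\zeta}-O(\delta^2)-o(1).$$
This exceeds $\zeta\delta/4$ for small $\delta$ and large $d$. Therefore
$$\log B_\delta(d)\ge\frac{\zeta\delta}4\,d\,2^{-(1+\zeta/2)/(2\delta)}\ge d\,2^{-(1+\zeta)/(2\delta)},$$
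where the last inequality holds once $\delta$ is small enough in terms of $\zeta$. $\square$
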